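# Minimal surface entropy and average area ratio for all complete metrics with scalar curvature at least −6

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a finite-volume hyperbolic 3-manifold, the hyperbolic metric uniquely maximizes the Lebesgue minimal surface entropy among all complete metrics with scalar curvature at least −6. In the cusped case this was known only under strong additional hypotheses. We also prove Gromov's conjecture on the average area ratio for proper maps of arbitrary nonzero degree. The proofs use Jacobi fields and do not use Ricci flow.

## 1. Introduction

Let $(M=\Gamma\backslash\mathbb H^3,h_0)$ be an oriented hyperbolic 3-manifold of finite volume, closed or cusped. Let $S_\varepsilon$ be the set of conjugacy classes $\Pi$ of closed orientable surface subgroups whose limit set is a $(1+\varepsilon)$-quasicircle. Write $\operatorname{area}_h(\Pi)$ for the infimal $h$-area in the homotopy class. The minimal surface entropy of Calegari–Marques–Neves [CMN] is
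$$\overline E(h)=\lim_{\varepsilon\to0}\limsup_{L\to\infty}\frac{\ln\#\{\Pi\in S_\varepsilon:\operatorname{area}_h(\Pi)\le4\pi(L-1)\}}{L\ln L}.$$
The Lebesgue entropy $\overline E_{\rm Leb}(h)$ of [MN] counts only those $\Pi$ whose $h_0$-minimal surface induces a probability measure on the frame bundle that is $\varepsilon$-close to Lebesgue measure, in a fixed metric for the weak-* topology. We use the known values $\overline E(h_0)=\overline E_{\rm Leb}(h_0)=2$; see [CMN, MN] and, for cusped $M$, [JV, Theorem A].

**Previous results.** Suppose that the scalar curvature of $h$ satisfies $R\ge-6$.

- For closed $M$, Lowe [Lo] proved $\overline E(h)\le2$ when $M$ is infinitesimally rigid. Lowe and Neves [LN] proved $\overline E_{\rm Leb}(h)\le2$ for every closed $M$. Both results include rigidity. The paper [LN] also gives an example with $\overline E(h)>2$ on a manifold containing a totally geodesic surface.
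- For cusped $M$, Jiang and Vargas Pallete [JV, Theorem D] proved $\overline E_{\rm Leb}(h)\le2$, with rigidity. They assume that $h$ is $C^0$-close to $h_0$, that it is $C^2$-asymptotic to a rescaled hyperbolic cusp, and that $\|Rm\|_{C^1}<\infty$.
- Their Theorem C gives $\overline E(h)\le 2$ when $M$ is infinitesimally rigid and $h$ is nonpositively curved outside a compact set. Its equality case again needs the asymptotic and curvature hypotheses.

All of these proofs use Ricci flow. We remove every auxiliary hypothesis from [JV, Theorem D].

**Theorem 1.** *Let $h$ be any complete metric on $M$ with $R\ge-6$. Then $\overline E_{\rm Leb}(h)\le2$, with equality if and only if $h$ is isometric to $h_0$. If $(M,h_0)$ contains no immersed totally geodesic surface of finite area, the same holds for $\overline E(h)$.*

The metric may have infinite volume and unbounded curvature, and least-area surfaces need not exist. We make no claim about $\overline E$ when totally geodesic surfaces are present.

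For a smooth proper map $T:(N^3,h)\to M$, Gromov's *average area ratio* is the mean area of the preimages of totally geodesic planes, per unit of hyperbolic area. By the coarea formula it equals
$$\operatorname{Area}(T)=\frac1{\operatorname{vol}(M)}\int_N\ \operatorname*{avg}_{n\in T_{T(x)}M,\ |n|=1}|dT_x^*n|\ d\mathrm{vol}_h(x).$$
This counts the entire preimage, and agrees with the formula in [LN] whenever the critical set of $T$ is null.

For closed manifolds with $R\ge-6$, Gromov [G, §2.4.C] proved $\operatorname{Area}(T)\ge\frac13|\deg T|$ and conjectured the sharp bound $|\deg T|$. Lowe and Neves [LN] proved the conjecture for local diffeomorphisms of closed manifolds. Jiang [J] proved a version for metrics near $h_0$ in dimensions $n\ge3$.

**Theorem 2.** *Let $(N,h)$ be a complete connected oriented 3-manifold with $R\ge-6$, and let $T:N\to M$ be smooth and proper, of nonzero degree. Then $\operatorname{Area}(T)\ge|\deg T|$, with equality if and only if $T$ is a Riemannian covering.*

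**Method.** Following Gromov's foliated Plateau problem [G], we minimize the mean area of a family of surfaces indexed by the planes of $\mathbb H^3$. The Schoen–Yau rearrangement of the second variation then gives Gromov's constant $1/3$.

The new ingredient is that the family is monotone for the causal order of de Sitter space, and hence differentiable almost everywhere. Its derivative is a Jacobi field with values in the future cone of $\mathbb R^{2,1}$. Normalizing this field gives a map to $\mathbb H^2$, whose energy supplies the missing $2/3$.

We also use a small prescribed mean curvature term, as in Gromov's $\mu$-bubbles, and the Gromov–Thurston smearing argument [Th, Chapter 6].

## 2. The variational problem

In Sections 2–5, $(N,h)$ is complete, connected and oriented. The map $T:N\to M$ is smooth, proper, surjective on $\pi_1$, and of degree $k>0$. It lifts to a proper equivariant map $T:\hat N\to\mathbb H^3$ of degree $k$, where $\hat N$ is a connected $\Gamma$-cover of $N$.

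Realize $\mathbb H^3$ as the future unit hyperboloid in $\mathbb R^{3,1}$. De Sitter space $\mathcal D=\{v:\langle v,v\rangle=1\}$ parametrizes the half-spaces
$$H_v=\{p:\langle p,v\rangle<0\},\qquad P_v=\partial H_v .$$
Write $v\prec w$ if $w-v$ is future timelike. This means that $H_v\subset H_w$ and the two planes are at positive distance.

Fix a smooth $\theta\ge0$ on $\mathbb H^3$ with $\sum_\gamma\theta\circ\gamma=1$, whose support projects properly to $M$. We also write $\theta$ for $\theta\circ T$. Normalize the invariant measure $dv$ by $\int_{\mathcal D}\int_{P_v}\theta\,dA\,dv=1$.

If $q$ is an invariant measure on $\mathcal D\times\hat N$, then $\int\theta\,dq$ is its mass on the quotient by $\Gamma$. Suppose $Z$ is an equivariant field tangent to $\hat N$, supported over a compact subset of $N$, with $\int\theta|Z|\,dq<\infty$. Then
$$\int d\theta(Z)\,dq=0.\tag{1}$$
To see this, insert $1=\sum\theta\circ\gamma$, translate each term back, and use $\sum d(\theta\circ\gamma)=0$.

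Put $\chi_v=1_{H_v}\circ T$. A *competitor* is an invariant measurable function $u:\mathcal D\times\hat N\to[0,1]$ such that $u-\chi\in L^1(\mathcal D\times B)$ for every compact $B\subset\hat N$. Define
$$\mathcal P_h(u)=\int_{\mathcal D}\int_{\hat N}\theta\,|Du_v|_h\,dv,\qquad \mathcal A(h)=\inf\{\mathcal P_h(u):u\text{ a competitor}\}.$$
The functional $\mathcal P_h$ is the supremum of $\iint u\operatorname{div}(\theta Z)$ over smooth compactly supported fields $Z(v,x)$ tangent to $\hat N$ with $|Z|\le1$. It is therefore weakly lower semicontinuous. Note that $\mathcal P_h(\chi)=\operatorname{Area}(T)$.

**Theorem 3.** *If $R\ge-6$, then $\mathcal A(h)\ge k$. If equality holds, $h$ is hyperbolic and has finite volume.*

We first prove a compactness estimate. A *wall system* is a $\sigma$-finite measure space $(W,\sigma)$ with a measure-preserving $\Gamma$-action and an equivariant measurable family of domains $H_w\subset\mathbb H^3$, subject to two conditions:

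- each $\partial H_w$ is a properly embedded disc asymptotic to a 2-quasicircle;
- $\sigma\{w:\partial H_w\cap L\ne\emptyset\}\le c(L)<\infty$ for every compact $L$.

The space $\mathcal D$ is an example. Put $\chi_w=1_{H_w}\circ T$.

**Lemma 4.** *For each compact $B\subset\hat N$ there are a bounded domain $B'\supset B$ and a constant $C$, depending on the wall system only through $c(\cdot)$, with the following property. If $u:W\times\Gamma B'\to[0,1]$ is invariant and $u-\chi\in L^1(W\times B')$, then*
$$\|u-\chi\|_{L^1(W\times B)}\le C+C\int_W|Du_w|(B')\,d\sigma .$$

*Proof.* The space $\mathcal Q$ of 2-quasicircles and single points is compact in the Hausdorff topology. It carries no $\Gamma$-invariant probability measure. Indeed, by Poincaré recurrence, almost every element would contain a fixed point of every loxodromic element of $\Gamma$. But every nonempty open subset of $S^2$ contains both fixed points of some such element.

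It follows that there are a finite set $S\subset\Gamma$ and a constant $C$, independent of $W$, such that
$$\|f\|_1\le C\sum_{\gamma\in S}\|f\circ\gamma^{-1}-f\|_1\qquad(f\in L^1(W)).\tag{2}$$
Otherwise, pushing almost invariant probability measures $|f|\sigma$ to $\mathcal Q$ and taking a limit would give an invariant one.

Fix a small ball $B_0\subset\hat N$ and a point $o\in\mathbb H^3$. Choose a smooth connected bounded $B'$ containing $B$, $B_0$ and $SB_0$. Choose a ball $L$ containing $T(B')$, $o$ and $So$. Outside a set of $w$ of measure at most $c(L)$, the function $1_{H_w}$ is constant on $L$. Hence
$$f(w)=\operatorname{avg}_{B_0}u_w-1_{H_w}(o)$$
is integrable. The Poincaré inequality on $B'$ bounds the right side of (2) by $C+C\int|Du_w|(B')\,d\sigma$. One more application of that inequality proves the lemma. ∎

## 3. A monotone family and its Jacobi fields

Let $\delta\ge0$. A competitor $1_X$ with $\mathcal P_h(1_X)<\infty$ is *$\delta$-stable* if the following hold for $v$ in an invariant conull set.

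**(a)** The boundary $\Sigma_v=\partial X_v$ is a smooth properly embedded surface. For each compact $B\subset \hat N$, the area of $\Sigma_v\cap B$ is bounded independently of $v$, and $1_{X_v}=\chi_v$ near $B$ for all $v$ outside a compact subset of $\mathcal D$.

**(b)** There are equivariant measurable families of smooth maps $\rho:\Sigma_v\to(0,\infty)$ and $\Phi:\Sigma_v\to P_v$ with
$$\frac{\Delta\rho}{\rho}+|d\Phi|^2\le\delta-\operatorname{Ric}(\nu,\nu)-|A|^2.\tag{3}$$
Here $\nu$ is the outward unit normal and $A$ is the second fundamental form.

**Proposition 5.** *If $\mathcal A(h)<\infty$ and $\delta>0$, there is a $\delta$-stable $X$ with $\mathcal P_h(1_X)\le\mathcal A(h)+\delta$.*

*Proof.* **Step 1: penalization.** Choose a competitor $u^0$ with $\mathcal P_h(u^0)<\mathcal A(h)+\delta/2$. Put
$$b_v(x)=\omega(x)\tanh\langle v,Tx\rangle,\qquad \mathcal F(u)=\mathcal P_h(u)+\iint\theta\,b\,(u-\chi),$$
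where $\omega:N\to(0,1]$ is smooth. We have $b(u-\chi)=|b||u-\chi|$ and $|\nabla b_v|\le|\nabla\omega|+\omega|dT|$.

Take $\omega$ to be a combination of a partition of unity with sufficiently small positive coefficients. Then $|\nabla b_v|\le\delta$ and $\mathcal F(u^0)\le\mathcal A(h)+\delta$.

We use two facts about $\mathcal F$ and the restricted problems below. First, the coarea formula gives $\mathcal F(u)=\int_0^1\mathcal F(1_{\{u>t\}})\,dt$. So almost every superlevel set of a minimizer is a minimizer.

Second, if $1_X$ is a minimizer, then almost every $X_v$ minimizes $\operatorname{Per}(X_v)+\int_{X_v}b_v$ under admissible changes in bounded sets. If not, there are a bounded open set $B$ and a set $V\subset\mathcal D$ of finite positive measure for which a change compactly supported in $B$ is an improvement. Choose these changes measurably, by von Neumann's selection theorem. Only finitely many $\gamma$ satisfy $\gamma B\cap B\neq\emptyset$, and each $\gamma\ne1$ fixes a null subset of $\mathcal D$. After shrinking $V$, the translates of $V\times B$ are therefore disjoint. Making the changes equivariantly lowers the functional, a contradiction.

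**Step 2: a monotone minimizer.** Let $U\Subset N$ be a smooth domain with preimage $\hat U$, and let $r>0$. Minimize the restriction of $\mathcal F$ to $\mathcal D\times\hat U$, using relative perimeter, subject to
$$u=\chi\quad\text{where }|\langle v,Tx\rangle|\ge r.$$
Weak-* compactness and coarea give a minimizer $1_X$.

Let $v\prec w$ be parameters at which the leafwise minimality of Step 1 holds. Then
$$X_v\setminus X_w\subset\{x:-\langle w-v,Tx\rangle<2r\}.$$
This set is bounded, since $w-v$ is future timelike and $T$ is proper. So we may compare $X_v$ with $X_v\cap X_w$, and $X_w$ with $X_v\cup X_w$. Submodularity of perimeter gives $\int_{X_v\setminus X_w}(b_v-b_w)\le0$. Since $b_v>b_w$, we get $X_v\subset X_w$ up to a null set.

Next let $u$ be any competitor. Choose a cutoff $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. The function
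$$\chi+\zeta(\langle v,Tx\rangle/r)(u-\chi)$$
satisfies the constraint. For $r\ge1$ the gradient of the cutoff is bounded on $\hat U$, independently of $r$. So the restricted functional of this function is at most
$$\mathcal F(u)+C_U\iint_{x\in\hat U,\ |\langle v,Tx\rangle|\ge r/2}\theta\,|u-\chi|.$$
The last term tends to $0$ as $r\to\infty$.

We can therefore choose $U_j\nearrow N$ and $r_j\to\infty$ so that the restricted minima have upper limit at most $\inf\mathcal F$. A weak-* limit of the restricted minimizers is a competitor by Lemma 4, and it minimizes $\mathcal F$. Monotonicity for almost every pair $v\prec w$ survives this limit. Taking a superlevel set gives a minimizer $1_X$ of $\mathcal F$ with $X_v\subset X_w$ for almost every pair $v\prec w$.

Fix a countable invariant family of functions $\varphi\ge0$ that is dense among the nonnegative functions in $C_c(\hat N)$. Put $I_\varphi(v)=\int_{X_v}\varphi$. Since $\prec$ is an open relation, monotonicity holds for every pair $v\prec w$ of common Lebesgue points of the $I_\varphi$. From now on we restrict to an invariant conull set of such points, on which leafwise minimality also holds.

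**Step 3: property (a).** The function $b_v$ is smooth and $|b_v|\le1$. Standard regularity theory for almost minimizing boundaries [Ma, Part III] gives smoothness of $\Sigma_v$, local area bounds and local volume density bounds, uniformly in $v$. It also shows that $L^1_{\rm loc}$ convergence $X_{w_j}\to X_v$, with $w_j\to v$, implies locally smooth convergence of the boundaries with multiplicity one.

Let $B'$ be the unit neighbourhood of $B$, and suppose $P_v$ is very far from $T(B')$. Assume $\chi_v=0$ on $B'$; the other case is symmetric. If $\overline{X_v}$ meets $B$, the density bound gives $\operatorname{vol}(X_v\cap B')\ge c>0$. By monotonicity,
$$\int_{B'}|1_{X_w}-\chi_w|\ge c$$
for almost every $w\succ v$ with $H_w\cap T(B')=\emptyset$.

The measure of these $w$ tends to infinity with the distance from $T(B')$ to $P_v$. Indeed, they include all suitably oriented planes that cross the connecting perpendicular almost orthogonally, at least a fixed distance from its ends. Since $1_X-\chi\in L^1(\mathcal D\times B')$, that distance is bounded. This proves (a).

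**Step 4: property (b).** In a chart of $\mathcal D$ with future timelike coordinate directions, each $I_\varphi$ agrees on our conull set with a function that is nondecreasing in each variable. Such functions are differentiable almost everywhere [CC]. Fix $v$ at which all the $I_\varphi$ are differentiable.

Let $e\in v^\perp=T_v\mathcal D$ be future timelike. Choose $w_j$ in the conull set and $t_j\downarrow0$ with $(w_j-v)/t_j\to e$. For large $j$ we have $X_{w_j}\supset X_v$, and the difference has volume $O(t_j)$ on compact sets.

Locally, $\Sigma_{w_j}$ is thus the normal graph of a function $f_j\ge0$ over $\Sigma_v$, with $f_j\to0$ smoothly and $\|f_j\|_{L^1}=O(t_j)$. Subtracting the mean curvature equations $H+b=0$ gives a linear elliptic equation for $f_j/t_j$. Its coefficients and right side converge smoothly.

By interior estimates, a subsequence of $f_j/t_j$ converges locally smoothly to a function $f_e\ge0$ satisfying
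$$-\Delta f_e+Vf_e=-\omega\operatorname{sech}^2\!\langle v,T\rangle\;\langle e,T\rangle,\qquad V=\partial_\nu b_v-\operatorname{Ric}(\nu,\nu)-|A|^2,\tag{4}$$
and
$$\int_{\Sigma_v}\varphi f_e=dI_\varphi(e).$$
The last identity determines $f_e$ and shows that it extends linearly in $e$. Thus $f_e=-\langle F,e\rangle$ for a smooth map $F:\Sigma_v\to v^\perp$. The same identity shows that $F$ is equivariant and measurable in $v$.

For every nonzero future causal $e$, we have $f_e\ge0$, and the right side of (4) is strictly positive. Hence $f_e$ cannot vanish anywhere. So $F$ is future timelike, and we write $F=\rho\Phi$ with $\rho>0$ and $\Phi\in P_v$.

Since $\langle\Phi,\Phi\rangle=-1$,
$$-\langle\Delta F,\Phi\rangle=\Delta\rho+\rho|d\Phi|^2.$$
Apply (4) at a point $x$ with the fixed vector $e=\Phi(x)$. This gives $\Delta\rho+\rho|d\Phi|^2\le V\rho$ at $x$, which implies (3). ∎

## 4. The sharp inequality

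Let $X$ be $\delta$-stable. For invariant functions $f$ on the surfaces, write
$$\int f\,dm=\int_{\mathcal D}\int_{\Sigma_v}\theta f\,dA\,dv.$$
The measure $m$ has finite mass $\mathcal P_h(1_X)$. We use the same mean integral for invariant leafwise 2-forms.

Call a component of $\Sigma_v$ *hyperbolic* if it is conformally covered by the disc. Write its Poincaré metric as $\lambda^2h|_{\Sigma_v}$, and put $\lambda=0$ on the other components. The function $\lambda$ is measurable, because its description by extremal holomorphic discs makes it upper semicontinuous under smooth convergence of surfaces. The symbol $\int_+$ denotes integration over the hyperbolic components.

**Proposition 6.** *Suppose $R$ is bounded below. Then*
$$\int_+\Big(\tfrac12|\nabla\log\rho|^2+|d\Phi|^2+\lambda^2\Big)dm\le\int_+\Big(\delta-\frac R2\Big)dm,\tag{5}$$
$$\int_+\operatorname{Jac}\Phi\,dm=k,\qquad \int_+\lambda^2\,dm\ge k.\tag{6}$$
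*Moreover, there is a compact set $K_0\subset N$, depending only on $T$, such that*
$$\int_+\eta^2\operatorname{Jac}\Phi\,dm\ge k-2\int_+|\nabla\eta||d\Phi|\,dm\tag{7}$$
*whenever $\eta\in C_c^\infty(N;[0,1])$ equals $1$ on $K_0$.*

*Proof.* By completeness, there are $\eta_j\in C_c^\infty(N;[0,1])$ that eventually equal $1$ on each compact set and satisfy $\|\nabla\eta_j\|_\infty\to0$.

**Step 1: proof of (5).** Let $K$ be the Gauss curvature of $\Sigma_v$. The Gauss equation gives
$$-\operatorname{Ric}(\nu,\nu)-|A|^2=K-\tfrac12(R+H^2+|A|^2).$$
On hyperbolic components, $K=\Delta\log\lambda-\lambda^2$. With $Y=\nabla\log\rho$ and $Z=\nabla\log\lambda$, inequality (3) therefore yields
$$\operatorname{div}(Y-Z)+|Y|^2+|d\Phi|^2+\lambda^2+R/2-\delta\le0.$$

Multiply by $\varphi^2\lambda^\tau$, where $0<\tau\le\frac12$ and $\varphi\in C_c^\infty(\hat N)$, and integrate by parts. Use the elementary inequalities
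$$|Y|^2+\tau|Z|^2-\tau Y\cdot Z\ge\tfrac34|Y|^2+\tfrac\tau2|Z|^2,$$
$$2\varphi\nabla\varphi\cdot(Y-Z)\le\varphi^2\big(\tfrac14|Y|^2+\tfrac\tau4|Z|^2\big)+\tfrac6\tau|\nabla\varphi|^2 .$$
On the hyperbolic part of each $\Sigma_v$ we obtain
$$\int\varphi^2\lambda^\tau\Big(\tfrac12|Y|^2+\tfrac\tau4|Z|^2+|d\Phi|^2+\lambda^2+\frac R2-\delta\Big)\le\frac6\tau\int\lambda^\tau|\nabla\varphi|^2.\tag{8}$$

Take $\varphi=\eta^2$ with $0\le\eta\le1$, and absorb the lower order terms using
$$C\eta^2\lambda^\tau\le\tfrac12\eta^4\lambda^{2+\tau}+C'\quad\text{on }\operatorname{supp}\eta.\tag{9}$$
Together with (a), this shows that $\lambda^\tau(1+|Y|^2+|Z|^2+\lambda^2)$ is $m$-integrable on the hyperbolic part over each compact subset of $N$.

Now repeat the computation with the multiplier $\theta\varphi^2\lambda^\tau$, where $\varphi\in C_c^\infty(N)$, and integrate over $v$. The term containing $d\theta$ vanishes by (1). Thus (8) also holds for the integral $\int_+dm$.

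Take $\varphi=\eta_j^2$. Since $m$ is finite, (9) gives $\int_+\lambda^{2+\tau}dm<\infty$. So the right side of (8) tends to $0$ as $j\to\infty$. Drop the term $|Z|^2$, let $j\to\infty$, and then let $\tau\to0$. The integrands are bounded below by the integrable function $-C(1+\lambda^2)$, so Fatou's lemma proves (5). In particular, $\int_+|d\Phi|^2dm<\infty$.

**Step 2: homotopy invariance.** Let $\Omega$ be the area form of $P_v$. Consider two equivariant measurable families of smooth maps $\Phi_0,\Phi_1:\Sigma_v\to P_v$ with finite mean energy. The geodesic homotopy between them gives an invariant 1-form $\alpha$ with
$$\Phi_1^*\Omega-\Phi_0^*\Omega=d\alpha,\qquad|\alpha|\le|d\Phi_0|+|d\Phi_1|.$$
The bound holds because a normal Jacobi field $J$ along a hyperbolic segment of length $\ell$ satisfies $\int|J|\le(|J(0)|+|J(\ell)|)\tanh(\ell/2)$.

Stokes' theorem and (1) give, for $\eta\in C_c^\infty(N)$,
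$$\int\eta^2(\Phi_1^*\Omega-\Phi_0^*\Omega)=-\int d(\eta^2)\wedge\alpha.\tag{10}$$
Taking $\eta=\eta_j$ shows that $\int\Phi_1^*\Omega=\int\Phi_0^*\Omega$. The same argument applies to $\int_+$.

**Step 3: a reference map.** Let $\pi_v$ be the nearest point projection to $P_v$. Fix an invariant family of disjoint horoballs covering the cusps. For almost every $v$, no centre $\xi$ of these horoballs lies on $\partial_\infty P_v$, so $\pi_v\xi\in P_v$ is defined.

Choose a smooth $\zeta:M\to[0,1]$ that is supported in the cusps and equals $1$ outside a compact set. On the horoball centred at $\xi$, let $\psi_v(p)$ be the point at fraction $\zeta(p)$ of the segment from $\pi_vp$ to $\pi_v\xi$. Elsewhere put $\psi_v=\pi_v$. Set $\Psi=\psi_v\circ T$. Then $d\Psi$ is supported over a fixed compact set $K_0\subset N$.

Represent $\xi$ by a future null vector. Then $\pi_v\xi=(\xi-\langle\xi,v\rangle v)/|\langle\xi,v\rangle|$. For $p$ and $v$ in compact sets, this gives
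$$|d\psi_v|\le C\big(1+\big|\log|\langle\xi,v\rangle|\big|\big).$$
The right side is locally square integrable in $v$, because $v\mapsto\langle\xi,v\rangle$ is a submersion. By (a), $\int|d\Psi|^2dm<\infty$.

Stokes' theorem and the degree formula give
$$\int_{\Sigma_v}\theta\,\Psi^*\Omega-k\int_{P_v}\theta\,\psi_v^*\Omega=\int_{\hat N}(1_{X_v}-\chi_v)\,d\theta\wedge\Psi^*\Omega.$$
By (a), the integrand on the right is absolutely integrable on $\mathcal D\times\hat N$. Its integral vanishes by (1).

Step 2, applied to the planes themselves and to the maps $\psi_v$ and the identity, gives $\int_{\mathcal D}\int_{P_v}\theta\,\psi_v^*\Omega\,dv=1$. Hence $\int\Psi^*\Omega=k$.

**Step 4: the nonhyperbolic components carry no degree.** We use the Kelvin–Nevanlinna–Royden argument. In polar coordinates about $p\in P_v$, put $\beta_p=\kappa(r)\,d\vartheta$. Here $\kappa$ is smooth and nondecreasing, vanishes near $0$, and equals $1/2\pi$ for $r\ge1$. Pointwise on $P_v$,
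$$\int_{P_v}d\beta_p\,dp=\Omega,\qquad\int_{P_v}\big(|\beta_p|^2+|d\beta_p|\big)\,dp=C<\infty.$$

On the space of triples $(v,x,p)$ with $x\in\Sigma_v$ and $p\in P_v$, an integral over the quotient by $\Gamma$ can be computed with either weight $\theta(x)$ or $\theta(p)$. The first weight shows that $|\Psi^*\beta_p|^2+|d\Psi^*\beta_p|$ is integrable on the quotient. The second then shows that, for almost every $(v,p)$,
$$\Psi^*\beta_p\in L^2(\Sigma_v),\qquad d\Psi^*\beta_p\in L^1(\Sigma_v).$$

A nonhyperbolic component is compact, or conformal to $\mathbb C$ or $\mathbb C^*$. It has cutoffs tending to $1$ with Dirichlet energy tending to $0$. So $d\Psi^*\beta_p$ has integral zero over that component. Switching back to the first weight, the nonhyperbolic components contribute zero to $\int\Psi^*\Omega$. Thus
$$\int_+\Psi^*\Omega=k.$$
Applying Step 2 to $\Psi$ and $\Phi$ proves the first part of (6). Formula (10) also proves (7), since $d\Psi=0$ wherever $\eta<1$.

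**Step 5: smearing.** Consider pairs $(v,y)$, where $y:\mathbb H^2\to\Sigma_v$ is a holomorphic covering of a hyperbolic component. The product of $dv$ with leafwise Liouville measure descends to a measure $\sigma$ on the quotient by $\Gamma$. Normalize it so that evaluation at a point sends it to $\lambda^2m$. By (5), $\sigma$ is finite. It is invariant under precomposition by $\mathrm{PSL}_2(\mathbb R)$.

For any positively oriented compact geodesic triangle $\triangle\subset\mathbb H^2$, invariance and Fubini's theorem give
$$\int\Big(\int_\triangle(\Psi y)^*\Omega\Big)d\sigma=k\operatorname{area}(\triangle).$$

For an oriented edge $e$, let $c_e(y)$ be the signed area between the curve $\Psi y(e)$ and the geodesic with the same endpoints. Coning from an endpoint gives $|c_e|\le\operatorname{length}\Psi y(e)$. So $c_e$ is integrable, because $\int_+\lambda|d\Psi|\,dm<\infty$. The half-turn about the midpoint of $e$ reverses the sign of $c_e$. Hence $\int c_e\,d\sigma=0$.

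The quantity $\int_\triangle(\Psi y)^*\Omega-\sum_ec_e(y)$ is the signed area of a geodesic triangle, so it is at most $\pi$. Therefore
$$k\operatorname{area}(\triangle)\le\pi\int_+\lambda^2dm.$$
Let $\operatorname{area}(\triangle)\to\pi$. ∎

Since $|d\Phi|^2\ge2\operatorname{Jac}\Phi$, formulas (5) and (6) give
$$6k\le\int_+(2\delta-R)\,dm.\tag{11}$$
Suppose $R\ge-6$ and $\mathcal A(h)<\infty$. Proposition 5 then yields $6k\le(6+2\delta)(\mathcal A(h)+\delta)$ for every $\delta>0$. This proves the inequality in Theorem 3.

## 5. Equality in Theorem 3

Assume $R\ge-6$ and $\mathcal A(h)=k$. We derive a Lagrange multiplier equation, in the spirit of the Fischer–Marsden static equation.

Let $\mathcal M$ be the set of positive Radon measures $\mu$ of mass at most $k$ on the unit tangent bundle of $N$ such that
$$\int\eta^2\operatorname{Ric}(\nu,\nu)\,d\mu\le-2k+18k\|\nabla\eta\|_\infty\tag{12}$$
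for all $\eta\in C_c^\infty(N;[0,1])$ with $\eta=1$ on $K_0$ and $\|\nabla\eta\|_\infty<1$. This set is convex and vaguely compact. Fix one such $\eta_0$ with $\|\nabla\eta_0\|_\infty<1/9$. By (12), every $\mu\in\mathcal M$ has positive mass over $\operatorname{supp}\eta_0$.

For a symmetric 2-tensor $l$, let $\operatorname{tr}_\nu l$ denote its trace on $\nu^\perp$.

**Lemma 7.** *Let $h_t$, $t\ge0$, be a smooth path of metrics such that, uniformly on $N$,*
$$h_t=h+tl+O(t^2),\qquad R(h_t)\ge-6+t\,r-O(t^2).$$
*Suppose that $l$ and $r$ are smooth and bounded, and that $3\operatorname{tr}_\nu l-r$ has compact support. Then some $\mu\in\mathcal M$ satisfies*
$$\int(3\operatorname{tr}_\nu l-r)\,d\mu\ge0.$$

*Proof.* Apply Proposition 5 to the complete metric $h_t$ with $\delta=t^2$, obtaining $X^t$. For small $s$, uniformly in $t$,
$$\mathcal P_{h_s}(1_{X^t})=a_t+s\,c_t+O(s^2),$$
where $a_t=\mathcal P_h(1_{X^t})\to k$ and $c_t$ is bounded. Restrict to a sequence $t\to0$ along which $c_t\to c$.

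Near-minimality of $X^t$ gives $a_t+tc_t\le a_s+tc_s+O(t^2)$. Letting $s\to0$ along the sequence, we obtain
$$a_t\le k+o(t).$$

Let $\mu_t$ be the distribution of the $h$-unit normals of the hyperbolic components of $\partial X^t$, weighted by mean $h$-area. Its mass is at most $a_t$. Pass to a vague limit $\mu$. Inequality (11) for $h_t$ gives
$$6k\le6a_t+t\int(3\operatorname{tr}_\nu l-r)\,d\mu_t+O(t^2),$$
so $\mu$ satisfies the required inequality.

It remains to check (12). Work in the metric $h_t$, and put $\epsilon=\|\nabla\eta\|_\infty$. For small $t$, the mass of $m$ is at most $2k$ and $\delta-R/2\le4$. By (5), $\int_+|d\Phi|^2dm\le8k$, and hence $\int_+|d\Phi|\,dm\le4k$. Then (7) gives
$$\int_+\eta^2|d\Phi|^2dm\ge2k-16k\epsilon.$$
Multiply (3) by $\eta^2$ and integrate by parts, using (1) and $\Delta\rho/\rho=\operatorname{div}Y+|Y|^2$. We get
$$\int_+\eta^2\big(\operatorname{Ric}(\nu,\nu)-\delta\big)\,dm\le\int_+\big(|\nabla\eta|^2-\eta^2|d\Phi|^2\big)\,dm\le-2k+18k\epsilon.$$
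Letting $t\to0$ proves (12). ∎

**The manifold $N$ is parabolic.** We claim that every nonnegative superharmonic function on $N$ is constant. Otherwise $N$ has a positive Green function. Choose $\zeta\in C_c^\infty(N)$ with $\zeta\ge0$ and $\zeta>0$ on $\operatorname{supp}\eta_0$. Its Green potential $\varphi$ is bounded and satisfies $\Delta\varphi=-\zeta$.

The path $h_t=(1+t\varphi)^4h$ satisfies the hypotheses of Lemma 7 with $l=4\varphi h$ and $r=24\varphi+8\zeta$. Here $3\operatorname{tr}_\nu l-r=-8\zeta$, which has negative integral against every $\mu\in\mathcal M$. This contradicts the lemma.

**The multiplier.** For compactly supported $l$, apply Lemma 7 to $h+tl$, with
$$r=DR(l)=-\Delta\operatorname{tr}l+\operatorname{div}\operatorname{div}l-\langle\operatorname{Ric},l\rangle.$$
As $\mu$ ranges over $\mathcal M$, the functionals $l\mapsto\int(3\operatorname{tr}_\nu l-DR(l))\,d\mu$ form a weak-* compact convex set. By the lemma, no $l$ makes all of them negative. The Hahn–Banach theorem gives $\mu\in\mathcal M$ with
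$$\int\big(3\operatorname{tr}_\nu l-DR(l)\big)\,d\mu=0\quad\text{for all compactly supported }l.\tag{13}$$

Take $l=\varphi h$ in (13). The projection of $\mu$ to $N$ is then a distributional solution of
$$2\Delta f+(R+6)f=0.$$
It therefore has a smooth, nonnegative, superharmonic density $f$. By parabolicity, $f$ is a constant, and it is positive because $\mu\neq0$. In particular, $N$ has finite volume.

Let $Q(x)$ be the conditional mean of $\nu\otimes\nu$ at $x$. Since $f$ is constant, (13) says that $\operatorname{Ric}=3Q-3h$. Using $\operatorname{tr}Q=1$, we compute
$$\langle\operatorname{Ric},Q\rangle=-2+\tfrac13|\operatorname{Ric}+2h|^2.$$
Substitute this into (12). Since $\mu$ has mass at most $k$,
$$\tfrac13\int\eta_j^2|\operatorname{Ric}+2h|^2d\mu\le18k\|\nabla\eta_j\|_\infty\longrightarrow0.$$
Thus $\operatorname{Ric}=-2h$, and $h$ is hyperbolic. Theorem 3 is proved. ∎

## 6. Proof of Theorem 2

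Orient $N$ so that the degree is positive. Since $T$ is proper and has nonzero degree, $T_*\pi_1N$ has finite index in $\Gamma$. Lifting $T$ to the corresponding cover divides both $\deg T$ and $\operatorname{Area}(T)$ by that index. So we may assume the setting of Section 2, and then
$$\operatorname{Area}(T)=\mathcal P_h(\chi)\ge\mathcal A(h)\ge k.$$
A Riemannian covering gives equality.

Conversely, suppose equality holds. Then $\chi$ minimizes $\mathcal P_h$. By Sard's theorem and Step 1 of Proposition 5, almost every $\Sigma_v=\{\langle v,T\rangle=0\}$ is a regular level set and a locally minimizing boundary. By continuity, the regular part of every $\Sigma_v$ is minimal.

Differentiating in $v$ shows that $F=T/|\nabla\langle v,T\rangle|$ satisfies the Jacobi equation. Hence $\chi$ is $0$-stable, with
$$\Phi=T|_{\Sigma_v},\qquad \rho=|\nabla\langle v,T\rangle|^{-1}.$$
Since $m$ has mass $k$, formulas (5) and (6) force the following $m$-almost everywhere: the component is hyperbolic, $R=-6$, $\nabla\rho=0$, and $\Phi$ is weakly conformal.

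Let $O$ be the nonempty open set where $dT$ is invertible. Over $O$, the measure $m$ has positive density on the bundle of all tangent planes. Thus $T$ is conformal on $O$, and its conformal factor $1/\rho$ is locally constant.

On a component of $O$, the function $|\det dT|$ is then a positive constant. So that component is closed and equals $N$. Since $R=-6$, the conformal factor is $1$. Finally, a proper local isometry is a Riemannian covering. ∎

## 7. Proof of Theorem 1

Take $N=M$ and $T=\mathrm{id}$, so that $\hat N=\mathbb H^3$ and $k=1$.

**Proposition 8.** *Let $\Pi_i\in S_{\varepsilon_i}$ with $\varepsilon_i\to0$. Suppose that the associated $h_0$-minimal surfaces equidistribute, or that $M$ contains no totally geodesic surface of finite area. Then*
$$\liminf_{i\to\infty}\frac{\operatorname{area}_h(\Pi_i)}{\operatorname{area}_{h_0}(\Pi_i)}\ge\mathcal A(h).$$

*Proof.* Pass to a subsequence on which the ratio converges to its lower limit $a$, which we may assume finite. Put $a_i=\operatorname{area}_{h_0}(\Pi_i)$. By [Se, U], the $h_0$-minimizer lifts to a properly embedded disc $D_i$ whose principal curvatures tend uniformly to $0$.

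We regard the translates of $D_i$ as a conformal current, as in [La]. Let $W_i=(\Gamma/\Pi_i)\times\{\pm\}$, and let $\sigma_i$ give each point mass $1/(2a_i)$. To $w=(\gamma\Pi_i,\pm)$ associate the corresponding side $H_w$ of $\gamma D_i$. Then
$$\int_{W_i}\int_{\partial H_w}\theta\,dA_{h_0}\,d\sigma_i=1.$$
A disc meeting a compact set has a definite amount of area in the unit neighbourhood of that set. So the $W_i$ are wall systems with a common bound $c(\cdot)$.

**The limit of the walls.** Fix $o\in\mathbb H^3$. Let $H_{v(w)}$ be the half-space tangent to $H_w$ at the point of $\partial H_w$ nearest to $o$. When $v(w)$ stays in a compact set, the curvature bound shows that $\partial H_w$ and $P_{v(w)}$ become uniformly $C^1$-close on compact sets. In particular, $v(\gamma w)-\gamma v(w)\to0$ for each fixed $\gamma$.

A subsequence of $v_*\sigma_i$ therefore converges vaguely to an invariant measure $\sigma$ on $\mathcal D$. The distributions of the unit normals of the discs converge to $dA_{P_v}\,d\sigma(v)$. If the surfaces equidistribute, this gives $\sigma=dv$.

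Under the other hypothesis, we first rule out escape of mass. On a minimal surface in a cusp, the height function $t$ satisfies $\Delta t=-2+|\nabla t|^2\le-1$. Let $A(t)$ be the area above height $t$ of a closed minimal surface. The divergence theorem and coarea give $A\le-A'$ almost everywhere, so $A(t)\le e^{-t}A(0)$.

Thus $\sigma$ corresponds to a $\mathrm{PSL}_2(\mathbb R)$-invariant probability measure on the frame bundle. By Ratner's theorem [R], each ergodic component is either Lebesgue measure or carried by a totally geodesic surface of finite area. So again $\sigma=dv$.

**The limit of the surfaces.** Choose a surface in the class $\Pi_i$ with $h$-area at most $\operatorname{area}_h(\Pi_i)+a_i/i$. Its lift to $\Pi_i\backslash\mathbb H^3$ is homologous to $\Pi_i\backslash D_i$. As a current, it is therefore the boundary of an integer-valued function that agrees, outside a compact set, with the indicator of one side of $\Pi_i\backslash D_i$.

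Truncate this function to $[0,1]$, which does not increase its total variation. Its lifts, and their complements for the opposite sides, give an invariant family $u^i_w$ with
$$\int_{W_i}\int\theta\,|Du^i_w|_h\,d\sigma_i\le a+o(1).$$
On each compact set, $u^i_w=\chi_w$ for all but finitely many $w$. Lemma 4 now gives $\|u^i-\chi\|_{L^1(W_i\times B)}\le C_B$ for each compact $B$, uniformly in $i$.

Push the measures $u^i_w(x)\,d\sigma_i\,d\mathrm{vol}_h$ forward by $(w,x)\mapsto(v(w),x)$. A subsequence converges vaguely to $u\,dv\,d\mathrm{vol}_h$, where $u$ is invariant and $0\le u\le1$. The same construction applied to $\chi_w$ has limit $\chi$. The uniform $L^1$ bound therefore shows that $u$ is a competitor. Testing against $\operatorname{div}(\theta Z)$ gives $\mathcal P_h(u)\le a$. ∎

Now let $0<a<\mathcal A(h)$. By Proposition 8, once $\varepsilon$ is small, every class counted by $\overline E_{\rm Leb}$ satisfies $\operatorname{area}_h(\Pi)\ge a\operatorname{area}_{h_0}(\Pi)$. Hence $\overline E_{\rm Leb}(h)\le\overline E_{\rm Leb}(h_0)/a$. Letting $a\to\mathcal A(h)$ and using Theorem 3,
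$$\overline E_{\rm Leb}(h)\le\frac2{\mathcal A(h)}\le2.$$

If $\overline E_{\rm Leb}(h)=2$, then $\mathcal A(h)=1$. By Theorem 3, $h$ is hyperbolic of finite volume, so it is isometric to $h_0$ by Mostow–Prasad rigidity.

Conversely, suppose $h=f^*h_0$ for a diffeomorphism $f$. Then $f$ is homotopic to an isometry of $h_0$. So $\operatorname{area}_h(\Pi)=\operatorname{area}_{h_0}(\Pi)$ for every $\Pi$, and the entropy is $2$.

When $M$ contains no totally geodesic surface of finite area, Proposition 8 applies to all sequences, and the same argument works for $\overline E$. ∎
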